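\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mcal}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}

\title{Almost all integers are sums of a square, a cube and a sixth power}
\author{Claude}
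\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that almost all integers have the form $x^2+y^3+z^6$ with $x,y,z\in\ZZ$.
More generally, for fixed nonzero $a,b,c$, the integral Hasse principle for $ax^2+by^3+cz^6=n$ fails only for a set of $n$ of density $0$.
The proof is unconditional, and rests on an asymptotic formula for the second moment of the number of representations.
\end{abstract}

\maketitle

\section{Introduction}

Fix nonzero integers $a,b,c$, and let
\[
F(\bm\xi)=F(x,y,z):=ax^2+by^3+cz^6.
\]
Call $n\in\ZZ$ \emph{admissible} if $F=n$ is soluble in $\ZZ_p$ for every prime $p$; there is no real obstruction.
The admissible integers have positive lower density, and if $a=b=c=1$ then every integer is admissible (Lemma~\ref{LEM:local}).
The failures of the \emph{integral Hasse principle} form the set
\begin{equation}\label{EQN:exceptional}
\mcal E:=\{n\in\ZZ:\ n\text{ is admissible}\}\setminus F(\ZZ^3).
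\end{equation}

Almost all positive integers are of the form $x^2+y^3+z^k$ when $k=3$ \cite{DH}, $k=4$ \cite{Roth}, or $k=5$ \cite{Vau80}, even with positive variables.
In those cases a typical $n$ has a power of $n$ representations.
The case $k=6$ is \emph{critical}, since $\frac12+\frac13+\frac16=1$: the region $x^2,\abs{y}^3,z^6\le N$ contains only $\asymp N$ integer points.
In fact, the number of nonnegative triples with $x^2+y^3+z^6\le N$ is asymptotic to
\[
\Gamma(\tfrac32)\Gamma(\tfrac43)\Gamma(\tfrac76)\,N=0.734\ldots N,
\]
so nonnegative triples miss over a quarter of the positive integers.

In the critical case, Robert \cite{Rob} used Hooley's $\Delta$-function \cite{Hoo79} to bound the second moment of the number of representations in positive variables (for positive $a,b,c$).
With the improvements of Koukoulopoulos and Tao \cite[Remark~2]{KT} and of La Bret\`eche and Tenenbaum \cite{BT}, this gives the upper bound $N(\log\log N)^{O(1)}$ for the second moment, and hence at least $N(\log\log N)^{-O(1)}$ represented integers up to $N$.
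A density $1$ statement calls for an asymptotic formula, over regions that allow cancellation between the terms of $F$.
Ghosh and Sarnak \cite{GS} carried out such an analysis for the Markoff cubic $x^2+y^2+z^2-xyz$.
For $x^3+y^3+z^3$, Diaconu \cite{Dia} and Wang \cite{Wang} obtained density $1$ results by assuming the required asymptotic formula.
For $F$ we need no hypothesis.

\begin{theorem}\label{THM:Hasse}
The set \eqref{EQN:exceptional} has density $0$ in $\ZZ$.
In particular, almost all integers are of the form $x^2+y^3+z^6$ with $x,y,z\in\ZZ$.

More precisely, fix $J\ge1$ and a function $\psi$ with $\psi(n)\to\infty$ as $\abs n\to\infty$.
Then for all admissible $n$ outside a set of density $0$, the equation $F(x,y,z)=n$ has at least $J$ integral solutions with $\max(x^2,\abs y^3,z^6)\le\psi(n)\abs n$.
\end{theorem}

We now state the second moment formula.
Let $P$ be large, and put
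\[
X:=P^3,\qquad Y:=P^2,\qquad N:=P^6,\qquad \tilde{\bm\xi}:=(x/X,\,y/Y,\,z/P),
\]
so that $F(\tilde{\bm\xi})=F(\bm\xi)/N$.
Let $\Omega:=\{(x,y,z)\in\RR^3: x,z>0\}$.
For a continuous, compactly supported $w\colon\Omega\to\RR$, let
\begin{equation}\label{EQN:r-and-I}
r_w(n):=\sum_{\bm\xi\in\ZZ^3:\,F(\bm\xi)=n}w(\tilde{\bm\xi}),\qquad
I_w(t):=\int_{F(x,y,z)=t}\frac{w(x,y,z)}{2\abs ax}\,dy\,dz.
\end{equation}
Thus $I_w$ is continuous, and is the density of the image of the measure $w(\bm\xi)\,d\bm\xi$ under $F$.
For $\theta\in\QQ/\ZZ$ of denominator $q$, let $G_2(\theta)$, $G_3(\theta)$, $G_6(\theta)$ be the averages of $e(\theta at^2)$, $e(\theta bt^3)$, $e(\theta ct^6)$ over $t\in\ZZ/q\ZZ$.
The singular series is
\[
\mf S:=\sum_{q\ge1}\mf s(q),\qquad
\mf s(q):=\sum_{r\in(\ZZ/q\ZZ)^\times}\abs{G_2(r/q)G_3(r/q)G_6(r/q)}^2 .
\]
Call $w$ a \emph{product weight} if it is a product of smooth functions of $x$, of $y$ and of $z$.

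\begin{theorem}\label{THM:moment}
Let $w_1,w_2\colon\Omega\to\RR$ be continuous and compactly supported.
As $P\to\infty$,
\begin{equation}\label{EQN:moment}
\sum_{n\in\ZZ}r_{w_1}(n)r_{w_2}(n)=N\int_\Omega w_1w_2+\mf S\,N\int_\RR I_{w_1}I_{w_2}+o(N).
\end{equation}
If $w_1,w_2$ are product weights, the error term is $O(N(\log N)^{-1/300})$.
\end{theorem}

A few comments may help to place these results.
\begin{enumerate}
\item The first term in \eqref{EQN:moment} counts the diagonal solutions of $F(\bm\xi_1)=F(\bm\xi_2)$, and the second is the Hardy--Littlewood prediction.
They have the same order, so the problem lies exactly at the square-root barrier of the circle method.
Wooley \cite{Woo} meets the same barrier for sums of two squares, two cubes and two sixth powers.
\item Theorem~\ref{THM:Hasse} is false for every bounded $\psi$; see Proposition~\ref{PROP:sharp}.
\item The deepest input is the Kim--Sarnak exponent $7/64$ towards the Ramanujan conjecture.
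Any exponent below $1/6$ would do.
\end{enumerate}

Here is an outline.
Factoring $x_1^2-x_2^2$ turns \eqref{EQN:moment} into a divisor sum over the values of $C+S$, where $C$ is a difference of cubes and $S$ is a difference of sixth powers.
In \S\ref{SEC:setup} we extract the main terms, by comparing divisors of size $N^{1/2}$ with divisors of size $N^{2/5}$.
This leaves a sum of the shape $\sum\lambda(C+S)$, where $\lambda$ is the difference of two divisor functions.
We apply Cauchy's inequality in $C$, as in Linnik's dispersion method \cite{Lin}.
If $C$ is then allowed to run over all integers, the resulting variance can be computed by spectral theory (\S\ref{SEC:correlations}).
But this only gives the bound $N(\log N)^{1/2}$, because $\sum\lambda(m)^2$ has order up to $N\log N$.

The main point is that differences of two cubes are unevenly distributed modulo primes $p\equiv1\bmod3$.
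Most of them lie in a set, defined by congruences, of density about $(\log N)^{-\kappa_0}$, where
\[
\kappa_0=\tfrac12(3\log3-1)=1.147\ldots>1 .
\]
In \S\ref{SEC:cubes} we construct a sieve majorant for such a set.
The variance can be computed in arithmetic progressions, so we may weight it by the majorant, and this more than repays the factor $\log N$.
(Wang \cite[\S2]{Wang} weights a variance by a Selberg sieve in the same way, in order to restrict it to primes.)
The remaining differences of cubes are rare enough for the $\Delta$-function to handle them.
This proves Theorem~\ref{THM:moment} in \S\ref{SEC:remainder}.
In \S\ref{SEC:cusp} we deduce Theorem~\ref{THM:Hasse} by the method of \cite{GS,Dia,Wang}, using weights that reach far along the real surface $F=0$.

\subsection{Conventions}

We write $e(t):=e^{2\pi it}$, and $\bm 1_E$ for the indicator of a condition $E$.
The symbol $\EE$ denotes a uniform average over a finite set.
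A set $\mcal A\subseteq\ZZ$ has density $0$ if $\#(\mcal A\cap[-N,N])=o(N)$.
Implied constants may depend on $a,b,c$, on $\eps>0$, and (except where we say otherwise in \S\ref{SEC:cusp}) on the weights.
A range such as $\bm z\ll P$ means $1\le z_1,z_2\le BP$, and $\bm y\ll Y$ means $\abs{y_1},\abs{y_2}\le BY$, for a fixed $B\geq1$ large enough to cover the supports of the weights.
We put
\[
L:=\log\log P,\qquad Z:=P^{1/L^2},\qquad U_0:=P^{12/5}.
\]
We will often use that $\prod_{p\mid n}(1+O(1/p))\ll L^{O(1)}$ for $0<\abs n\le P^{O(1)}$.

Let $\tau$ be the divisor function, and let $\Delta(n):=\max_{u\in\RR}\#\{d\mid n: e^u<d\le e^{u+1}\}$.
We need the following facts \cite[Lemma~61.1 and Theorem~70]{HT}:
\begin{equation}\label{EQN:Delta-facts}
\Delta(mn)\le\tau(m)\Delta(n),\qquad \sum_{n\le t}\Delta(n)\ll t(\log t)^\eps\quad(t\ge2).
\end{equation}

\section{Second moment setup and main terms}\label{SEC:setup}

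Until \S\ref{SUBSEC:final}, let $w_i(x,y,z)=w_{i,2}(x)w_{i,3}(y)w_{i,6}(z)$, for $i=1,2$, be fixed product weights.
The equation $F(\bm\xi_1)=F(\bm\xi_2)$ reads
\[
a(x_1^2-x_2^2)=C(\bm y)+S(\bm z),\qquad C(\bm y):=b(y_2^3-y_1^3),\quad S(\bm z):=c(z_2^6-z_1^6).
\]
Put $W_3(\bm y):=w_{1,3}(y_1/Y)w_{2,3}(y_2/Y)$ and $W_6(\bm z):=w_{1,6}(z_1/P)w_{2,6}(z_2/P)$.

\subsection{Divisors at two scales}

Let
\[
\Phi(s,t):=w_{1,2}\Bigl(\frac{s+t}2\Bigr)w_{2,2}\Bigl(\frac{s-t}2\Bigr),\qquad V(s,t):=\Phi\Bigl(s,\frac t{as}\Bigr).
\]
Both functions are smooth and compactly supported in $\RR_{>0}\times\RR$.
For $U_0\le U\le X$, let
\begin{equation}\label{EQN:tau_U}
\tau_U(m):=\sum_{\substack{u,v\in\ZZ:\ auv=m\\ u\equiv v\bmod2}}\Phi\Bigl(\frac uU,\frac{vU}N\Bigr)
=\sum_{u\ge1}\bm 1_{m\equiv au^2\bmod 2\abs au}\,V\Bigl(\frac uU,\frac mN\Bigr).
\end{equation}
Substituting $(u,v)=(x_1+x_2,x_1-x_2)$ gives
\begin{equation}\label{EQN:moment-as-divisor-sum}
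\sum_nr_{w_1}(n)r_{w_2}(n)=\sum_{\bm y,\bm z}W_3(\bm y)W_6(\bm z)\,\tau_X(C(\bm y)+S(\bm z)).
\end{equation}
Define $\lambda(m):=\tau_X(m)-\tau_{U_0}(m)$ for $m\ne0$, and $\lambda(0):=0$.

\begin{lemma}\label{LEM:lambda}
The function $\tau_U$ is supported on $\abs m\ll N$.
We have $\tau_U(0)\ll U$, and $\tau_U(m)\ll\Delta(\abs m)\ll N^\eps$ for $m\ne0$.
Also $\sum_m\lambda(m)^2\ll N\log N$.
\end{lemma}

\begin{proof}
Only $u\asymp U$ contribute to \eqref{EQN:tau_U}.
This gives all but the last claim, which follows from
\[
\sum_{m\ne0}\tau_U(m)^2\ll\sum_{u,u'\asymp U}\frac N{\operatorname{lcm}(u,u')}\ll\frac N{U^2}\sum_{u,u'\asymp U}\gcd(u,u')\ll N\log N.\qedhere
\]
\end{proof}

\subsection{The short divisor sum}

Let $\mf J:=\int_\RR I_{w_1}I_{w_2}$.

\begin{proposition}\label{PROP:short}
The series $\mf S$ converges, and
\[
\sum_{\bm y,\bm z}W_3(\bm y)W_6(\bm z)\,\tau_{U_0}(C(\bm y)+S(\bm z))=\mf S\mf JN+O(NP^{-1/15+\eps}).
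\]
\end{proposition}

\begin{proof}
For $\gcd(r,q)=1$ we have the standard bounds
\begin{equation}\label{EQN:complete-sums}
G_2(r/q)\ll q^{-1/2},\quad G_3(r/q)\ll q^{-1/3},\quad \sum_{t\bmod q}e\Bigl(\frac{rbt^3+ht}q\Bigr)\ll q^{1/2+\eps}\gcd(q,h).
\end{equation}
(See \cite[Theorem~4.2 and Lemma~4.1]{Vau97}; common factors of $q$ with $a$ or $b$ only affect the constants.)
Let $R(q;T)$ count the pairs $1\le z_1,z_2\le T$ with $q\mid S(\bm z)$.
Separating $z_1=z_2$ and using the divisor bound gives
\begin{equation}\label{EQN:R-bound}
\sum_{Q<q\le2Q}R(q;T)\ll QT+T^{2+\eps}.
\end{equation}
By \eqref{EQN:complete-sums} and orthogonality, $\mf s(q)\ll q^{-8/3}R(q;q)$.
So \eqref{EQN:R-bound} with $T=2Q$, summed dyadically, gives
\begin{equation}\label{EQN:series-tail}
\sum_{q>Q}\mf s(q)\ll Q^{-2/3+\eps}.
\end{equation}

Detecting the congruence in \eqref{EQN:tau_U} with additive characters, we get
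\[
\tau_{U_0}(m)=\sum_{\theta\in\QQ/\ZZ}J_\theta(m/N)e(\theta m),\qquad
J_\theta(t):=\sum_{u\ge1:\,2au\theta\in\ZZ}\frac{e(-\theta au^2)}{2\abs au}V\Bigl(\frac u{U_0},t\Bigr).
\]
Let $q$ be the denominator of $\theta$.
Then $u$ runs over multiples of $q/\gcd(q,2a)$.
Thus $J_\theta=0$ unless $q\ll U_0$.
Moreover $J_\theta$ is supported in a fixed interval, and its $j$th derivative is $O_j(1/q)$.

\emph{Case~1: $q\le P^{1/10}$.}
The function $u\mapsto\bm 1_{2au\theta\in\ZZ}\,e(-\theta au^2)$ has period $q$.
Its mean is $\abs{G_2(\theta)}^2$, as one sees by putting $x_2=u-x_1$ in the average of $e(\theta a(x_1^2-x_2^2))$.
Splitting $u$ into classes modulo $q$, we get
\[
J_\theta(t)=\abs{G_2(\theta)}^2J^\ast(t)+O(q/U_0),\qquad J^\ast(t):=\int_0^\infty\frac{V(s,t)}{2\abs as}\,ds .
\]
Here $J^\ast$ is the density of the image of $w_{1,2}(x_1)w_{2,2}(x_2)\,dx_1\,dx_2$ under $a(x_1^2-x_2^2)$.
So the integral of $W_3W_6J^\ast((C+S)/N)$ over $\RR^4$ is $\mf JN$.
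Now split $\bm y,\bm z$ into classes modulo $q$, and replace the sums by integrals.
The contribution of $\theta$ is
\[
\abs{G_2(\theta)G_3(\theta)G_6(\theta)}^2\,\mf JN+O(qP^5).
\]
By \eqref{EQN:series-tail}, these $\theta$ contribute $\mf S\mf JN+O(NP^{-1/15+\eps})$ in total.

\emph{Case~2: $P^{1/10}<q\ll U_0$.}
Write $J_\theta(t)=\int\hat J_\theta(\beta)e(\beta t)\,d\beta$, where $\hat J_\theta(\beta)\ll q^{-1}(1+\abs\beta)^{-10}$.
For fixed $\beta$, the sum over $\bm y,\bm z$ factors as $\overline{\Sigma_{1,3}}\,\Sigma_{2,3}\,\overline{\Sigma_{1,6}}\,\Sigma_{2,6}$, where
\[
\Sigma_{i,3}:=\sum_yw_{i,3}(y/Y)\,e\bigl((\theta+\beta/N)by^3\bigr),\qquad
\Sigma_{i,6}:=\sum_zw_{i,6}(z/P)\,e\bigl((\theta+\beta/N)cz^6\bigr).
\]
Poisson summation modulo $q$ and \eqref{EQN:complete-sums} give
\[
\frac{\abs{\Sigma_{i,3}}}{(1+\abs\beta)^2}\ll Yq^{-1/3}+\frac Yq\sum_{h\ne0}\frac{q^{1/2+\eps}\gcd(q,h)}{(1+\abs hY/q)^2}\ll Yq^{-1/3}+q^{1/2+2\eps}.
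\]
By orthogonality, the sum of $\abs{\Sigma_{i,6}}^2$ over all $\theta\in q^{-1}\ZZ/\ZZ$ is $\ll qR(q;BP)$.
By \eqref{EQN:R-bound}, the range $Q<q\le2Q$ therefore contributes
\[
\ll P^\eps(P^4Q^{-2/3}+Q)(QP+P^2).
\]
This is $O(P^{6-1/15+\eps})$ throughout $P^{1/10}\le Q\ll P^{12/5}$.
\end{proof}

\subsection{Reduction to a bilinear sum}

For $l,n\in\ZZ$, let
\begin{equation}\label{EQN:define-D-E}
\alpha(l):=\sum_{\bm z:\,S(\bm z)=l}W_6(\bm z),\qquad
D(n):=\sum_{l\ne0}\alpha(l)\lambda(n+l),\qquad
E:=\sum_{y_1\ne y_2}W_3(\bm y)D(C(\bm y)).
\end{equation}

\begin{proposition}\label{PROP:reduction}
We have $\sum_nr_{w_1}(n)r_{w_2}(n)=N\int w_1w_2+\mf S\mf JN+E+O(N^{99/100})$.
\end{proposition}

\begin{proof}
In \eqref{EQN:moment-as-divisor-sum}, write $\tau_X(m)=\tau_{U_0}(m)+\lambda(m)+(\tau_X(0)-\tau_{U_0}(0))\bm 1_{m=0}$.
The first term is treated by Proposition~\ref{PROP:short}.
The second gives $E+O(P^{5+\eps})$, since only $O(P^5)$ tuples have $y_1=y_2$ or $z_1=z_2$.

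For the third, consider the solutions of $C+S=0$.
Those with $S\ne0$ number $O(P^{2+\eps})$, because $y_2-y_1$ divides $S$, and $y_2-y_1$ and $S$ determine $\bm y$ in $O(1)$ ways.
The others have $y_1=y_2$ and $z_1=z_2$.
Since $\tau_X(0)=X\int w_{1,2}w_{2,2}+O(1)$ and $\tau_{U_0}(0)\ll U_0$, the third term gives $N\int w_1w_2+O(P^3U_0)$.
\end{proof}

\section{Correlations in arithmetic progressions}\label{SEC:correlations}

In this section we prove the following estimate.
What matters is that the exponent of $P$ is less than $4$.

\begin{proposition}\label{PROP:correlation}
There is an absolute constant $A$ such that, uniformly for integers $M\ge1$, $m_0$, and $l\ne0$,
\[
\sum_{m\equiv m_0\bmod M}\lambda(m)\lambda(m-l)\ll M^AP^{37/10}.
\]
\end{proposition}

The sum is empty unless $l=ah$ with $h\in\ZZ$ and $0<\abs h\ll N$, which we assume from now on.
Let $M_1:=2M$.
For an integer matrix $\gamma=\left(\begin{smallmatrix}u&u'\\v'&v\end{smallmatrix}\right)$, let $\varphi(\gamma)$ be the indicator of the conditions
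\[
auv\equiv m_0\bmod M,\qquad u\equiv v\bmod2,\qquad u'\equiv v'\bmod2.
\]
It depends only on $\gamma\bmod M_1$.
For $U,U'\in[U_0,X]$, let
\begin{equation}\label{EQN:define-T}
T(U,U'):=\sum_{m\equiv m_0\bmod M}\tau_U(m)\tau_{U'}(m-l)
=\sum_{\det\gamma=h}\varphi(\gamma)\,\Phi\Bigl(\frac uU,\frac{vU}N\Bigr)\Phi\Bigl(\frac{u'}{U'},\frac{v'U'}N\Bigr).
\end{equation}
We will show that $T(U,U')$ hardly depends on $(U,U')$.
No main term has to be evaluated.

\subsection{Elementary work}

\begin{lemma}\label{LEM:elementary}
Fix $\eta>0$, and suppose $M\le X^{\eta/2}$.
There is a quantity $T_0$, independent of $U$ and $U'$, such that
\[
T(U,U')=T_0+O_\eta(M^3N^{1+\eps}/U_0)\qquad\text{whenever }UU'\le X^{2-\eta}.
\]
\end{lemma}

\begin{proof}
Fix $u,u'$, and let $g:=\gcd(u,u')$.
Fix also integers $v_0,v_0'$ representing classes modulo $M_1$.
The equation $uv-u'v'=h$ has solutions with $(v,v')\equiv(v_0,v_0')\bmod M_1$ if and only if
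\begin{equation}\label{EQN:solubility}
g\mid h\quad\text{and}\quad M_1\mid \frac hg-\frac ugv_0+\frac{u'}gv_0'.
\end{equation}
In that case $m=auv$ runs over a full residue class modulo $\abs aM_1uu'/g$, and this modulus is $O(NX^{-\eta/2})$.
By Poisson summation, the sum of $V(u/U,m/N)V(u'/U',(m-l)/N)$ over the class is
\[
\frac{Ng}{\abs aM_1UU'}\Psi\Bigl(\frac u{U},\frac{u'}{U'}\Bigr)+O_\eta(N^{-10}),\qquad
\Psi(s,s'):=\frac1{ss'}\int_\RR V(s,t)V(s',t-l/N)\,dt.
\]
Let $\chi_g(u/g,u'/g)$ be $(\abs aM_1)^{-1}$ times the number of classes $(v_0,v_0')$ that satisfy \eqref{EQN:solubility} and have $\varphi=1$.
For each $g\mid h$, this formula defines a function $\chi_g\ll M$ on $(\ZZ/M_1\ZZ)^2$.
Removing the condition $\gcd(u/g,u'/g)=1$ by M\"obius inversion, we get
\[
T(U,U')=\frac N{UU'}\sum_{g\mid h}\sum_{k\ge1}\mu(k)\,g\sum_{j,j'\ge1}\chi_g(kj,kj')\,\Psi\Bigl(\frac{gkj}U,\frac{gkj'}{U'}\Bigr)+O_\eta(1).
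\]
The inner sum vanishes unless $gk\le H$, for some $H\asymp\min(U,U')$.
If $gk\le H$, we split $j,j'$ into classes modulo $M_1$ and find that it equals
\[
\bar\chi_{g,k}\,\frac{UU'}{(gk)^2}\int\Psi+O\Bigl(M^3\frac{\max(U,U')}{gk}\Bigr),
\]
where $\bar\chi_{g,k}\ll M$ is the mean of $\chi_g(kj,kj')$.
The error terms contribute $O(M^3N^{1+\eps}/H)$.
Extending the sum of the main terms to all $k$ costs $O(MN^{1+\eps}/H)$.
So the lemma holds with
\[
T_0:=N\int\Psi\cdot\sum_{g\mid h}\sum_{k\ge1}\frac{\mu(k)\bar\chi_{g,k}}{gk^2}.\qedhere
\]
\end{proof}

\subsection{Spectral work}

The case $U=U'=X$ lies just outside Lemma~\ref{LEM:elementary}.
We reach it by counting lattice points with a spectral gap, a standard method (see \cite{DRS,COU}).
We give the details because we need uniformity in both $h$ and $M$.

Let $\GG:=\operatorname{PGL}_2$, let $\Ad$ be the adeles of $\QQ$, and let $[\GG]:=\GG(\QQ)\backslash\GG(\Ad)$.
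Let $\KK_p:=\GG(\ZZ_p)$, with Haar measure $1$, and let $\KK_\infty:=\operatorname{PO}(2)$.
For $g\in\GG(\QQ_v)$, define $y_v(g)\ge1$ by $g\in\KK_v\diag(t,1)\KK_v$ with $\abs t_v=y_v(g)$.
Let $L^2_0$ be the orthogonal complement in $L^2([\GG])$ of the characters $\chi\circ\det$, where $\chi^2=1$.
Put $\vartheta:=7/64$.

We use the following known bound.
If $\pi_v$ is a local component of an irreducible representation in the spectral decomposition of $L^2_0$, and $\phi_1,\phi_2$ are $\KK_v$-finite unit vectors, then
\begin{equation}\label{EQN:matrix-coefficients}
\abs{\langle\pi_v(g)\phi_1,\phi_2\rangle}\ll_\eps(\dim\langle\KK_v\phi_1\rangle\dim\langle\KK_v\phi_2\rangle)^{1/2}\,y_v(g)^{-1/2+\vartheta+\eps},
\end{equation}
uniformly in $v$ and $\pi_v$.
Indeed, $\pi_v$ is tempered or is a complementary series of parameter at most $\vartheta$, by \cite[Appendix~2]{Kim} and \cite[Theorem~1]{BB}.
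Then \eqref{EQN:matrix-coefficients} is \cite[Lemma~9.1]{Ven}, which rests on \cite{CHH}.

\begin{lemma}\label{LEM:spectral}
There is an absolute constant $A_1$ such that for $M\le X$ and $1\le H\le X^{1/5}$,
\[
T(X/H,X/H)=T(X,X)+O\bigl((HM)^{A_1}X^{1+2\vartheta+\eps}\bigr).
\]
\end{lemma}

\begin{proof}
Let $d_H:=\diag(H,H^{-1})$.
By \eqref{EQN:define-T},
\[
T(X/H,X/H)=\sum_{\det\gamma=h}\varphi(\gamma)\,\mcal F(d_H\gamma/X)
\]
for a fixed $\mcal F\in C_c^\infty(\operatorname M_2(\RR))$.
Also $\varphi=\prod_{p\mid M_1}\varphi_p$, where $\varphi_p$ is the indicator of a subset of $\operatorname M_2(\ZZ_p/M_1\ZZ_p)$ stable under $\gamma\mapsto-\gamma$.
We use nothing else about $\mcal F$ and $\varphi$.
After changing the sign of a column, we may thus assume $h>0$.

\emph{Step~1: An automorphic kernel.}
Define $f=\prod_vf_v$ on $\GG(\Ad)$ as follows.
\begin{itemize}
\item The function $f_\infty$ is supported on $\SL_2(\RR)/\{\pm1\}$, where $f_\infty(\pm g):=\mcal F(\sqrt h\,g/X)+\mcal F(-\sqrt h\,g/X)$.
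\item If $p\nmid M_1$, then $f_p$ is the indicator of the image of $\{\gamma\in\operatorname M_2(\ZZ_p):\det\gamma\in h\ZZ_p^\times\}$.
\item If $p\mid M_1$, then $f_p$ is the indicator of the image of $\{\gamma\in\operatorname M_2(\ZZ_p):\det\gamma=h,\ \varphi_p(\gamma)=1\}$.
\end{itemize}
Let $\KK\subseteq\prod_p\KK_p$ be the image of the principal congruence subgroup of level $8M_1$; it has index $O(M^3)$.
Then $f$ is bi-invariant under $\KK$.
(For $p\mid M_1$, any element of $1+8M_1\ZZ_p$ has a square root in $1+M_1\ZZ_p$.)

Take an element of $\GG(\QQ)$ in the support of $\prod_pf_p$, with positive determinant.
Rescaling a rational lift prime by prime, we find a lift $\gamma\in\operatorname M_2(\ZZ)$ with $\det\gamma=h$.
It is unique up to sign, also over each $\QQ_p$, and so $\varphi(\gamma)=1$.
The converse is clear.
Hence the kernel $\mcal K(x,y):=\sum_{\gamma\in\GG(\QQ)}f(x^{-1}\gamma y)$ of the right convolution operator $R(f)$ satisfies
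\[
T(X/H,X/H)=\mcal K(d_H^{-1},1).
\]
Let $\mcal K_0$ be the kernel of the restriction of $R(f)$ to $L^2_0$.
Then $\mcal K-\mcal K_0$ is a finite linear combination of functions $\chi(\det x)\chi(\det y)$, so its value at $(d_H^{-1},1)$ is independent of $H$.
It remains to bound $\mcal K_0(d_H^{-1},1)$.

\emph{Step~2: The operator norm.}
We claim that
\begin{equation}\label{EQN:operator-norm}
\norm{R(f)}_{L^2_0\to L^2_0}\ll M^3X^{1+2\vartheta+\eps}.
\end{equation}
The function $f_\infty$ is bounded, and is supported on $\norm g\ll X/\sqrt h$.
Its left and right Lie derivatives have the same shape as $f_\infty$, with $\mcal F$ replaced by another fixed test function.
Expand $f_\infty=\sum_{j,k}f_\infty^{j,k}$ in a Fourier series under $\SO(2)\times\SO(2)$.
Then $f_\infty^{j,k}\ll(1+\abs j)^{-2}(1+\abs k)^{-2}$, with support in $\norm g\ll X/\sqrt h$.

Let $\Pi_j$ be the projection onto the $\KK$-fixed vectors of $\SO(2)$-weight $j$ in $L^2_0$.
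The $(j,k)$ term of $R(f)$ is unchanged on composing with $\Pi_j$ on the left and $\Pi_k$ on the right.
Decompose $L^2_0$ into irreducibles, which are tensor products, and apply \eqref{EQN:matrix-coefficients} at $\infty$ and at the primes dividing $hM_1$.
At all other primes, $f_p=\bm 1_{\KK_p}$.
For $g$ in the support in question, we get
\[
\norm{\Pi_jR(g)\Pi_k}\ll M^3X^\eps\prod_vy_v(g)^{-1/2+\vartheta+\eps}.
\]
Now $y_\infty(g)\asymp\norm g^2$, and the set $\norm g\le t$ in $\SL_2(\RR)$ has volume $O(t^2)$.
On the support of $f_p$ we have $y_p(g)=p^i$ with $0\le i\le v_p(h)$, and the set $y_p(g)=p^i$ has volume at most $2p^i$.
Integrating over $g$, and summing over $j,k$, gives
\[
\norm{R(f)}_{L^2_0\to L^2_0}\ll M^3X^{O(\eps)}(X/\sqrt h)^{1+2\vartheta}h^{1/2+\vartheta}.
\]
This is \eqref{EQN:operator-norm}.
The same bound holds with $f_\infty$ replaced by any of its left and right derivatives of bounded order.

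\emph{Step~3: Pointwise values.}
Let $x\in\SL_2(\RR)$.
The map $g\mapsto\GG(\QQ)xg$ is injective on $\mcal B\times\KK$, where $\mcal B$ is a ball of radius $\asymp\norm x^{-2}$ about $1\in\GG(\RR)$.
Apply Sobolev's inequality on $\mcal B$, and then the Riesz representation theorem.
For smooth $\KK$-invariant functions $\phi$ on $[\GG]$, we obtain
\[
\phi(x)=\sum_{\mcal D}\langle\mcal D\phi,\phi_{x,\mcal D}\rangle,\qquad\norm{\phi_{x,\mcal D}}_{L^2}\ll(M\norm x)^{O(1)}.
\]
Here $\mcal D$ runs over the monomials of degree at most $2$ in a basis of $\mf{sl}_2(\RR)$, and the $\phi_{x,\mcal D}$ are compactly supported and independent of $\phi$.
Use this formula in both variables of $\mcal K_0$.
Differentiating $\mcal K_0$ amounts to differentiating $f_\infty$ on the left or the right.
So \eqref{EQN:operator-norm} gives $\mcal K_0(d_H^{-1},1)\ll(HM)^{O(1)}X^{1+2\vartheta+\eps}$, as required.
\end{proof}

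\begin{proof}[Proof of Proposition~\ref{PROP:correlation}]
Fix $\eta\in(0,1/5]$ with $A_1\eta\le1/100$.
If $M>X^{\eta/2}$, the claim follows from Lemma~\ref{LEM:lambda}, provided $A$ is large.
Suppose $M\le X^{\eta/2}$.
The terms $m=0$ and $m=l$ contribute $O(XN^\eps)$ to each $T(U,U')$.
Up to this error, our sum equals
\[
T(X,X)-T(X,U_0)-T(U_0,X)+T(U_0,U_0).
\]
By Lemma~\ref{LEM:spectral} with $H=X^\eta$, we may replace $T(X,X)$ by $T(X^{1-\eta},X^{1-\eta})$, at a cost of $O(M^{A_1}X^{39/32+1/100+\eps})$.
Since $U_0=X^{4/5}$, Lemma~\ref{LEM:elementary} now applies to all four terms, and $T_0$ cancels.
Finally, $X^{39/32+1/100}<P^{3.69}$ and $N/U_0=P^{3.6}$.
\end{proof}

\section{Statistics of differences of two cubes}\label{SEC:cubes}

Fix a large constant $p_0>6\abs{abc}$.
For primes $p>p_0$ with $p\equiv1\bmod3$, let
\[
\rho_p(n):=p^{-1}\,\#\{\bm y\in\FF_p^2:C(\bm y)=n\}.
\]
Then $\rho_p$ has mean $1$ on $\FF_p$, and $\rho_p(0)=3-2/p$.
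Let $\chi$ be a cubic character modulo $p$.
The Jacobi sum $\mcal J=\sum_t\chi(t)\chi(1-t)$ has modulus $\sqrt p$, and by \cite[Chapter~8, \S3]{IR},
\begin{equation}\label{EQN:Gauss}
\rho_p(n)=1+\frac{2\operatorname{Re}(\chi(n/b)^2\mcal J)-2}p\qquad(n\ne0).
\end{equation}
In particular, $\frac12\le\rho_p\le3$.
Let $\kappa(s):=3^s-1-3s+s^2$.
The constant $\kappa_0$ of the introduction is $\kappa'(1)/2$.

\begin{lemma}\label{LEM:rho-moments}
Uniformly for $s\in[-3,3]$ and $m\in\ZZ$, the following hold:
\begin{enumerate}
\item $\EE_{n\in\FF_p}[\rho_p(n)^s]=1+\kappa(s)p^{-1}+O(p^{-3/2})$.
\item $\EE_{\bm z\in\FF_p^2}[\rho_p(m-S(\bm z))]=1+O(p^{-3/2}+p^{-1}\bm 1_{p\mid m})$.
\item $\EE_{\bm z\in\FF_p^2}[\rho_p(m-S(\bm z))^s]=1+O(p^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho_p=1+\delta$.
By \eqref{EQN:Gauss}, we have $\delta(n)\ll p^{-1/2}$ for $n\ne0$, and
\[
\sum_{n\ne0}\delta(n)=-2+O(p^{-1}),\qquad\sum_{n\ne0}\delta(n)^2=2+O(p^{-1/2}).
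\]
By Taylor expansion, $\sum_n\rho_p(n)^s=3^s+(p-1)-2s+s(s-1)+O(p^{-1/2})$.
This is (1).

The average in (2) equals $1+\sum_{r\ne0}\abs{G_3(r/p)G_6(r/p)}^2e(-rm/p)$.
As a function of $r\in\FF_p^\times$, the factor $\abs{G_3G_6}^2$ is $O(p^{-2})$ and is invariant under multiplication by sixth powers.
So it is a combination of six multiplicative characters, with coefficients $O(p^{-2})$.
The resulting Gauss sums are $O(p^{1/2})$ if $p\nmid m$, and $O(p)$ otherwise.
This gives (2).

Finally, $\rho_p(n)^s=1+s\delta(n)+O(p^{-1}+\bm 1_{p\mid n})$, and $S(\bm z)=m$ has at most $6p$ solutions in $\FF_p^2$.
So (3) follows from (2).
\end{proof}

Let $\mcal P$ be the set of primes $p\equiv1\bmod3$ with $p_0<p\le Z$.
Then $\sum_{p\in\mcal P}p^{-1}=L/2+O(\log L)$.
Define
\[
\ell(n):=\sum_{p\in\mcal P}\log\rho_p(n)-1.01L ,
\]
and call $n$ \emph{typical} if $\ell(n)\ge0$.

\begin{proposition}\label{PROP:majorants}
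There are functions $\nu_+,\nu_-\colon\ZZ\to\RR_{\ge0}$ with the following properties.
\begin{enumerate}
\item We have $\nu_+(n)\ge1$ if $n$ is typical, and $\nu_-(n)\ge1$ if it is not.
\item Each of $\nu_\pm$ is a linear combination of indicators of residue classes to moduli at most $P^{o(1)}$, and the absolute values of the coefficients sum to at most $P^{o(1)}$.
\item $\sum_{\bm z\ll P}\nu_+(m-S(\bm z))\ll P^2(\log P)^{-1.01}L^{O(1)}$, uniformly for $0<\abs m\ll N$.
\item $\sum_{\bm y\ll Y}\nu_-(C(\bm y))\ll Y^2(\log P)^{-0.0034}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use truncated exponentials, as in \cite{RS}.
Let $k:=2\lceil A_2L\rceil$, where $A_2$ is a large constant, and let $\exp_k(t):=\sum_{0\le j\le k}t^j/j!$.
Since $k$ is even, Taylor's theorem shows that $\exp_k(t)\ge e^t$ for $t\le0$.
It also shows that for all real $t$,
\begin{equation}\label{EQN:truncated-exp}
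\exp_k(t)\le e^t+t^k/k!\le e^t+2^{-k}(e^{2t}+e^{-2t}).
\end{equation}
Clearly $\exp_k(t)\ge1$ for $t\ge0$.
So (1) holds for the positive functions
\[
\nu_+:=\exp_k(\ell),\qquad\nu_-:=\exp_k(-\ell/20).
\]
The function $\ell$ is a combination of indicators of classes to moduli at most $Z$, with coefficients of total size $O(Z^2)$.
Since $Z^k=P^{O(1/L)}$, property (2) follows.

Let $(\mcal H,\sigma)$ be either $(m-S(\bm z),1)$ or $(C(\bm y),-1/20)$.
We must bound the average of $\exp_k(\sigma\ell(\mcal H))$ over a box with sides $\gg P$.
By (2), it differs by $O(P^{-1+o(1)})$ from the average over all pairs of residues modulo $\prod_{p\in\mcal P}p$.
In the latter average the primes are independent, so the mean of $e^{s\ell(\mcal H)}$ is
\begin{equation}\label{EQN:Euler-product}
e^{-1.01sL}\prod_{p\in\mcal P}\EE[\rho_p(\mcal H)^s].
\end{equation}
Note that $\EE_{\bm y}[\rho_p(C(\bm y))^s]=\EE_n[\rho_p(n)^{1+s}]$.
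By parts (1) and (3) of Lemma~\ref{LEM:rho-moments}, the quantity \eqref{EQN:Euler-product} is at most $e^{O(L)}$ for $\abs s\le2$, uniformly in $m$.
If $A_2$ is large, the terms with the factor $2^{-k}$ in \eqref{EQN:truncated-exp} thus contribute $O((\log P)^{-2})$.

It remains to estimate \eqref{EQN:Euler-product} at $s=\sigma$.
In the first case, Lemma~\ref{LEM:rho-moments}(2) gives the bound $(\log P)^{-1.01}L^{O(1)}$, proving (3).
In the second case, Lemma~\ref{LEM:rho-moments}(1) gives $(\log P)^{\beta+o(1)}$, where
\[
\beta=\frac{1.01}{20}+\frac{\kappa(0.95)}2=0.0505-0.05392\ldots<-0.0034 .
\]
This proves (4).
\end{proof}

\section{Bounding the remainder}\label{SEC:remainder}

Recall $D(n)$ and $E$ from \eqref{EQN:define-D-E}.
Write $E=E_++E_-$, where $E_+$ collects the terms in which $C(\bm y)$ is typical.

\subsection{Typical differences}

For $k\in\{3,6\}$, the equation $t_1^k+t_2^k=t_3^k+t_4^k$ has $O(T^{2-\delta})$ solutions in positive integers $t_i\le T$ with $\{t_1,t_2\}\ne\{t_3,t_4\}$, for some $\delta>0$ \cite{Hoo80,SW}.
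Let
\[
R_3(n):=\#\{\bm y\ll Y:C(\bm y)=n\},\qquad R_6(l):=\#\{\bm z\ll P:S(\bm z)=l\}.
\]
It follows that
\begin{equation}\label{EQN:paucity}
\sum_nR_3(n)^2\ll Y^2,\qquad\sum_{l\ne0}R_6(l)(R_6(l)-1)\ll P^{2-\delta}.
\end{equation}
(The first sum is the fourth moment of a cubic Weyl sum, so Minkowski's inequality reduces it to the case of positive variables.)

\begin{proposition}\label{PROP:typical}
We have $E_+\ll N(\log P)^{-0.005}L^{O(1)}$.
\end{proposition}

\begin{proof}
By Cauchy's inequality, \eqref{EQN:paucity}, and Proposition~\ref{PROP:majorants}(1),
\[
E_+^2\ll P^4\,\mcal V,\qquad
\mcal V:=\sum_{n\in\ZZ}\nu_+(n)D(n)^2=\sum_{l,l'\ne0}\alpha(l)\alpha(l')\sum_n\nu_+(n)\lambda(n+l)\lambda(n+l').
\]
If $l\ne l'$, the inner sum is $O(P^{3.7+o(1)})$, by Propositions~\ref{PROP:majorants}(2) and~\ref{PROP:correlation}.
Since $\sum_l\abs{\alpha(l)}\ll P^2$, these terms contribute $O(P^{7.7+o(1)})$ to $\mcal V$.

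The terms $l=l'$ contribute
\[
\sum_{m}\lambda(m)^2\sum_{l\ne0}\alpha(l)^2\nu_+(m-l).
\]
Here $0<\abs m\ll N$.
We have $\alpha(l)^2\ll R_6(l)+R_6(l)(R_6(l)-1)$, and $\nu_+\le P^{o(1)}$.
So by \eqref{EQN:paucity} and Proposition~\ref{PROP:majorants}(3), the sum over $l$ is $O(P^2(\log P)^{-1.01}L^{O(1)})$, uniformly in $m$.
Lemma~\ref{LEM:lambda} now gives $\mcal V\ll P^8(\log P)^{-0.01}L^{O(1)}$, and the result follows.
\end{proof}

\subsection{Atypical differences}

The next lemma is a bound of the type in \cite{NT,Rob}.
We can afford to lose $(\log P)^\eps$, and this permits a short proof that is uniform in $n$.

\begin{lemma}\label{LEM:Delta}
Uniformly for $0<\abs n\ll N$,
\[
\sum_{\bm z\ll P:\ n+S(\bm z)\ne0}\Delta(\abs{n+S(\bm z)})\ll P^2(\log P)^\eps.
\]
\end{lemma}

\begin{proof}
Put $\mcal H:=n+S(\bm z)$.
Let $g(d)$ be the proportion of $\bm z\in(\ZZ/d\ZZ)^2$ with $d\mid\mcal H$.
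Then $g$ is multiplicative, and
\begin{equation}\label{EQN:level}
\#\{\bm z\ll P:d\mid\mcal H\}=g(d)\bigl((BP)^2+O(dP)\bigr)\qquad(d\le P).
\end{equation}
Expanding in Gauss sums, as for Lemma~\ref{LEM:rho-moments}(2), gives
\[
g(p)=p^{-1}+O(p^{-3/2}+p^{-1}\bm 1_{p\mid n}).
\]
For $j\ge2$ we have $g(p^j)\ll p^{-2}$, by Hensel's lemma applied to $\bm z\not\equiv\bm0\bmod p$.
We also have $g(p^j)\ll p^{-j/6}$, because any residue has $O(p^{5j/6})$ sixth roots modulo $p^j$.
Hence
\begin{equation}\label{EQN:prime-powers}
g(p^j)\ll p^{-3/2-j/24}\qquad(j\ge2).
\end{equation}

We also use van der Corput's observation (see \cite{Lan}) that every positive integer $m\le P^7$ has a divisor $d\le P^{1/4}$ with $\tau(m)\ll\tau(d)^{A_3}$, where $A_3$ is absolute.
(Write $m$ as a product of $O(1)$ factors, each either prime or at most $P^{1/4}$.)
With \eqref{EQN:level}, this gives
\begin{equation}\label{EQN:tau-square}
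\sum_{\bm z\ll P:\ \mcal H\ne0}\tau(\abs{\mcal H})^2\ll P^2\sum_{d\le P^{1/4}}\tau(d)^{2A_3}g(d)\ll P^2(\log P)^{O(1)}.
\end{equation}
Write $\abs{\mcal H}=sm$, where the primes dividing $s$ are at most $Z$, and those dividing $m$ exceed $Z$.

\emph{Case~1: $s>P^{1/4}$.}
Then $s$ has a divisor $s'\in(P^{1/5},P^{1/4}]$.
By \eqref{EQN:level}, \eqref{EQN:prime-powers}, and Rankin's trick with exponent $1/\log Z$, the number of such $\bm z$ is
\[
\ll P^2\sum_{s'}g(s')\ll P^{2-1/(5\log Z)}\prod_{p\le Z}(1+O(p^{-1}))\ll P^2e^{-L^2/5}(\log P)^{O(1)}.
\]
By Cauchy's inequality and \eqref{EQN:tau-square}, their contribution is $O(P^2)$.

\emph{Case~2: $s\le P^{1/4}$.}
By \eqref{EQN:Delta-facts}, we have $\Delta(\abs{\mcal H})\ll\Delta(s)\tau(d)^{A_3}$ for some $d\mid m$ with $d\le P^{1/4}$.
Fix $s$ and $d$.
The relevant $\bm z$ satisfy $sd\mid\mcal H$, and $p\nmid\mcal H$ for all $p\in(p_0,Z]$ with $p\nmid s$.
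Apply an upper bound sieve of level $P^{1/10}$ \cite[Chapter~6]{IK}.
By \eqref{EQN:level}, the remainder terms total $O(g(sd)P^{1.7+\eps})$.
So the number of these $\bm z$ is
\[
\ll g(s)g(d)\Bigl(P^2\prod_{p_0<p\le Z,\ p\nmid s}(1-g(p))+P^{1.8}\Bigr)\ll g(s)g(d)\,\frac{P^2L^{O(1)}}{\log P}.
\]
The sum of $\tau(d)^{A_3}g(d)$ over $d$ is at most $\prod_{Z<p\le P}(1+O(p^{-1}))\ll L^{O(1)}$.

To sum over $s$, let $g_1$ be multiplicative, with $g_1(p):=\abs{g(p)-p^{-1}}$ and $g_1(p^j):=g(p^j)$ for $j\ge2$.
Then $g(s)\le\sum_{s_1s_2=s}g_1(s_1)/s_2$.
By \eqref{EQN:Delta-facts} and \eqref{EQN:prime-powers},
\[
\sum_{s\le P}\Delta(s)g(s)\le\sum_{s_1\ge1}\tau(s_1)g_1(s_1)\sum_{s_2\le P}\frac{\Delta(s_2)}{s_2}\ll L^{O(1)}(\log P)^{1+\eps}.
\]
Combining these bounds proves the lemma.
\end{proof}

\subsection{Completing the second moment}\label{SUBSEC:final}

\begin{proof}[Proof of Theorem~\ref{THM:moment}]
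First suppose that $w_1,w_2$ are product weights.
By Lemmas~\ref{LEM:lambda} and~\ref{LEM:Delta}, we have $D(n)\ll P^2(\log P)^\eps$ for $0<\abs n\ll N$.
So by parts (1) and (4) of Proposition~\ref{PROP:majorants},
\[
E_-\ll P^2(\log P)^\eps\sum_{\bm y\ll Y}\nu_-(C(\bm y))\ll N(\log P)^{\eps-0.0034}.
\]
Since $0.0034>1/300$, Propositions~\ref{PROP:typical} and~\ref{PROP:reduction} give the stated error term.

By bilinearity, \eqref{EQN:moment} holds for finite sums of product weights.
Now let $w$ be continuous and compactly supported in $\Omega$.
Fix a product weight $w^+\ge0$ that equals $1$ on a neighborhood of a box containing the support of $w$.
For each $\delta>0$, there is a finite sum $w'$ of product weights with $\abs{w-w'}\le\delta w^+$.
Then $\abs{I_w-I_{w'}}\le\delta I_{w^+}$, and
\[
\sum_n(r_w(n)-r_{w'}(n))^2\le\delta^2\sum_nr_{w^+}(n)^2\ll\delta^2N.
\]
Apply this to $w_1$ and $w_2$, use Cauchy's inequality, and let $\delta\to0$.
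\end{proof}

\section{Applying weights with a long cusp}\label{SEC:cusp}

For integers $M\ge1$ and $n$, let
\begin{equation}\label{EQN:sigma_M}
\sigma_M(n):=\frac{\#\{\bm\xi\in(\ZZ/M\ZZ)^3:F(\bm\xi)=n\}}{M^2}=\sum_{\theta\in M^{-1}\ZZ/\ZZ}G_2(\theta)G_3(\theta)G_6(\theta)e(-\theta n).
\end{equation}
This is multiplicative in $M$.
It has mean $1$ in $n$, and mean square $\mf S_M:=\sum_{q\mid M}\mf s(q)$.
Let $M_K:=\prod_{p\le K}p^K$.
Then $\mf S_{M_K}\to\mf S$ as $K\to\infty$.

\subsection{Local densities}

\begin{lemma}\label{LEM:local}
There is a constant $p_1$ such that for all $p>p_1$, $K\ge1$ and $n\in\ZZ$,
\[
\sigma_{p^K}(n)\ge\sigma_p(n)-p^{-2}\ge\tfrac12 .
\]
Every $n\equiv a\bmod M_0$ is admissible, where $M_0:=\prod_{p\le p_1}p^{3+v_p(a)}$.
If $a=b=c=1$, then every integer is admissible.
\end{lemma}

\begin{proof}
For $p\nmid6abc$, the gradient of $F$ vanishes on $\FF_p^3$ only at the origin.
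So the first inequality follows from Hensel's lemma.
The second holds for large $p$, since $\sigma_p(n)=1+O(p^{-1/2})$ by \eqref{EQN:sigma_M}.
Thus $F=n$ is soluble in $\ZZ_p$ for $p>p_1$.
If $n\equiv a\bmod M_0$ and $p\le p_1$, then $n/a\in1+p^3\ZZ_p$ is a square.

Let $a=b=c=1$.
One of $n,n-1$ is odd, and so is a cube in $\ZZ_2$.
For some $y$ we have $n-y^3\equiv1\bmod3$, and then $n-y^3$ is a square in $\ZZ_3$.
For $p\ge5$, choose $z\in\{0,1\}$ with $p\nmid n-z^6$.
Then $x^2+y^3=n-z^6$ defines an elliptic curve over $\FF_p$.
It has an affine point by Hasse's bound, and this point lifts to $\ZZ_p$.
\end{proof}

\begin{lemma}\label{LEM:rarely-small}
For each $\eps>0$ there is an $\eta>0$ such that, for every $K\ge p_1$, the admissible $n$ with $\sigma_{M_K}(n)<\eta$ have upper density at most $\eps$.
\end{lemma}

\begin{proof}
For $p>p_1$, the function $\sigma_p-1$ has mean $0$ and mean square $\mf s(p)\ll p^{-2}$.
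By Lemma~\ref{LEM:local}, the mean of $1/\sigma_{p^K}$ is therefore at most $1+O(p^{-2})$.
By the Chinese remainder theorem, $\prod_{p_1<p\le K}\sigma_{p^K}^{-1}$ has mean $O(1)$, uniformly in $K$.
So $\prod_{p_1<p\le K}\sigma_{p^K}(n)\gg\eps$ outside a set of density at most $\eps/2$.

Choose $j$ with $p_12^{-j}\le\eps/2$, and discard the $n$ divisible by $p^j$ for some $p\le p_1$.
Let $n$ be a remaining admissible integer, let $p\le p_1$, and take $\bm\xi\in\ZZ_p^3$ with $F(\bm\xi)=n$.
Since
\[
3x\,\partial_xF+2y\,\partial_yF+z\,\partial_zF=6n,
\]
some partial derivative at $\bm\xi$ has valuation at most $j$.
By Hensel's lemma, we may vary the other two coordinates freely within their classes modulo $p^{2j+1}$ and still solve $F=n$.
Thus $\sigma_{p^K}(n)\ge p^{-4j-2}$ for all $K$.
The lemma follows.
\end{proof}

\subsection{The variance}

\begin{proposition}\label{PROP:variance}
Fix $M\ge1$ and a continuous, compactly supported $w\colon\Omega\to\RR$.
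Then
\[
\lim_{P\to\infty}\frac1N\sum_{n\in\ZZ}\bigl(r_w(n)-\sigma_M(n)I_w(n/N)\bigr)^2=\int_\Omega w^2+(\mf S-\mf S_M)\int_\RR I_w^2 .
\]
\end{proposition}

\begin{proof}
Expand the square.
Theorem~\ref{THM:moment} evaluates $\sum r_w(n)^2$.
Splitting $n$ into classes modulo $M$ gives $N^{-1}\sum\sigma_M(n)^2I_w(n/N)^2\to\mf S_M\int I_w^2$.
Splitting $\bm\xi$ into classes modulo $M$ shows that
\[
\frac1N\sum_nr_w(n)\sigma_M(n)I_w(n/N)=\frac1N\sum_{\bm\xi\in\ZZ^3}\sigma_M(F(\bm\xi))\,w(\tilde{\bm\xi})I_w(F(\tilde{\bm\xi}))
\]
tends to $\EE_{\bm\xi\bmod M}[\sigma_M(F(\bm\xi))]\int w\cdot(I_w\circ F)$.
This also equals $\mf S_M\int I_w^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:Hasse}]
Since $t^3$ takes both signs, there is a compact interval on which $-(bt^3+c)/a\ge3$.
Fix a nonzero continuous $\phi_1\colon\RR\to[0,1]$ supported in it.
Fix a continuous $\phi_0\colon\RR\to[0,1]$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.
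For $R\ge4$, let $\phi_R\colon\RR\to[0,1]$ be continuous, supported in $[1,2R]$, and equal to $1$ on $[2,R]$.
On $\Omega$, define
\[
w(x,y,z):=\phi_0(F(x,y,z))\,\phi_1(y/z^2)\,\phi_R(z).
\]
In the rest of the proof, implied constants do not depend on $R$.

Suppose $\abs t\le2$, $z\ge1$ and $\phi_1(y/z^2)\ne0$.
Then $z^6\le(t-by^3-cz^6)/a\ll z^6$, so $F=t$ has a unique solution $x>0$, and $x\asymp z^3$.
Hence $w$ has compact support in $\Omega$, and by \eqref{EQN:r-and-I},
\begin{equation}\label{EQN:log-growth}
I_w(t)\asymp\phi_0(t)\int\phi_R(z)\frac{dz}z\asymp\phi_0(t)\log R,\qquad\int w^2\le\int w=\int I_w\ll\log R.
\end{equation}

Let $\eps\in(0,1)$, and take $\eta$ from Lemma~\ref{LEM:rarely-small}.
Choose $R$ large in terms of $\eps$, $\eta$ and $J$.
Then choose $M=M_K$, with $K\ge p_1$ so large that $(\mf S-\mf S_M)\int I_w^2\le1$.
Finally, let $P\to\infty$.
If $\abs n\le N$, $\sigma_M(n)\ge\eta$ and $r_w(n)<J$, then \eqref{EQN:log-growth} gives
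\[
\sigma_M(n)I_w(n/N)-r_w(n)\gg\eta\log R.
\]
By Proposition~\ref{PROP:variance} and \eqref{EQN:log-growth}, the number of such $n$ is
\[
\ll\frac{N\log R}{(\eta\log R)^2}\le\eps N.
\]
So by Lemma~\ref{LEM:rarely-small}, all but $O(\eps N)$ admissible $n\in[-N,N]$ satisfy $r_w(n)\ge J$ and $\abs n\ge\eps N$.
Since $w\le1$, each of these has at least $J$ representations with $\max(x^2,\abs y^3,z^6)\ll R^6N$.
For large $N$, this bound is below $\psi(n)\abs n$.
As $\eps$ was arbitrary, we are done, the case $a=b=c=1$ being covered by Lemma~\ref{LEM:local}.
\end{proof}

We finish by showing that $\psi$ has to be unbounded.
The analogous fact for three cubes is in \cite[\S1]{Dia}.

\begin{proposition}\label{PROP:sharp}
Fix $H\ge1$.
The admissible $n$ for which $F=n$ has no integral solution with $\max(x^2,\abs y^3,z^6)\le H\abs n$ have positive lower density.
\end{proposition}

\begin{proof}
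Let $p\equiv1\bmod6$ be a large prime, and let $\chi$ be a character of order $6$ modulo $p$.
Expanding $G_2G_3G_6$ in \eqref{EQN:sigma_M} into Gauss sums gives ten terms, indexed by $(\chi^3,\chi^{\pm2},\chi^i)$ with $1\le i\le5$.
The product of the three characters is trivial for two of them, and equals $\chi$ for exactly one.
So for $n\not\equiv0\bmod p$,
\[
\sigma_p(n)=1+p^{-1}\Theta(n)+O(p^{-3/2}),
\]
where $\Theta$ is a real-valued combination of $\chi,\dots,\chi^5$, with $\abs\Theta\le8$, in which the coefficient of $\chi$ has modulus $1$.
On $\FF_p^\times$, the function $\Theta$ has mean $0$ and mean square at least $1$, so its minimum is at most $-1/16$.
Hence $\sigma_p(n_p)\le1-1/(20p)$ for some $n_p$.

Combine many of the classes $n_p\bmod p$ with the class $a\bmod M_0$ from Lemma~\ref{LEM:local}.
We obtain a class $n_0\bmod M$ of admissible integers with $\sigma_M(n_0)<1/(8H)$.
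The number of $\bm\xi\in\ZZ^3$ with $\max(x^2,\abs y^3,z^6)\le HN$ and $F(\bm\xi)\equiv n_0\bmod M$ is asymptotic to $8H\sigma_M(n_0)N/M$.
This is less than half the number of $n\in[-N,N]$ in the class.
\end{proof}

\section{Other critical questions}

Our argument does not show that almost all \emph{primes} are of the form $x^2+y^3+z^6$.
The saving in Theorem~\ref{THM:moment} is much less than a full power of $\log N$, and Lemma~\ref{LEM:Delta} does not see whether the common value of $F(\bm\xi_1)$ and $F(\bm\xi_2)$ is prime.
A power saving in \eqref{EQN:moment} would be very useful here.

The other critical ternary exponents are $(2,4,4)$ and $(3,3,3)$.
Are almost all admissible integers of the form $x^2+y^4-z^4$?
The set of shifts in \eqref{EQN:define-D-E} would then have $N^{1/2}$ elements rather than $N^{1/3}$, and the off-diagonal terms in Proposition~\ref{PROP:typical} would be out of reach of our argument even under the Ramanujan conjecture.

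\end{document}
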